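\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\la}{\lambda}\newcommand{\ep}{\varepsilon}\newcommand{\dl}{\delta}
\newcommand{\ga}{\gamma}\newcommand{\si}{\sigma}
\newcommand{\Pb}{{\rm Prob}\,}\newcommand{\wt}{{\rm wt}}
\newcommand{\cN}{{\cal N}}\newcommand{\cL}{{\cal L}}\newcommand{\cP}{{\cal P}}
\newcommand{\sect}[2]{\setcounter{equation}{0}\renewcommand{\theequation}{#1.\arabic{equation}}\begin{center}{\bf #2}\end{center}}
\newcommand{\st}[1]{\medskip\noindent{\bf #1}.}
\begin{document}

\begin{center}{\large\bf Permutations, Painlev\'e and the Slow Bond Singularity}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}{\bf Abstract}\end{center}
We study Ulam's problem when about $\la n$ random points on the diagonal of a square are added to about $n^2$ random points inside it. The longest increasing subsequence then has length $(2+\Delta(\la)+o(1))\,n$. Basu, Sidoravicius and Sly, in solving the slow bond problem, showed that $\Delta(\la)>0$ for every $\la>0$. We prove that $\Delta(\la)=\exp(-\la^{-1+o(1)})$ as $\la\to0$. This is the essential singularity predicted in the physics literature, with the predicted exponent. We also show that the Painlev\'e II limit theorems for the symmetric and hyperoctahedral groups survive the extra points when $\la\le(\log n)^{-1-\alpha}$ and fail when $\la\ge(\log n)^{-1+\alpha}$, for any fixed $\alpha>0$.

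\sect{1}{I. Introduction}

The points of a Poisson process of intensity one in the square $[0,n]^2$ define a uniformly random permutation. By a formula of I.~Gessel \cite{G}, the length $\ell(n)$ of its longest increasing subsequence satisfies
\[\Pb(\ell(n)\le k)=e^{-n^2}D_k(n),\]
where $D_k(n)$ is the $k\times k$ Toeplitz determinant with symbol $e^{n(z+1/z)}$. J.~Baik, P.~Deift and K.~Johansson \cite{BDJ} proved that
\begin{equation}\lim_{n\to\infty}\Pb\Big(\frac{\ell(n)-2n}{n^{1/3}}\le s\Big)=F(s),\label{bdj}\end{equation}
where $F$ is the Painlev\'e II distribution of \cite{TW1}. C.~Tracy and H.~Widom \cite{TW2} expressed $D_k$ through Painlev\'e V. They also treated the hyperoctahedral group, for which the points are symmetric about the center of the square. There the scale is $2^{2/3}n^{1/3}$ and the limit is $F^2$.

One would like to know how large a perturbation these laws can withstand. The classical test is to add uniformly distributed points on the diagonal, their number being Poisson with mean $\la n$. Call the new length $\ell_\la(n)$. By superadditivity there is a constant $\Delta(\la)\ge0$ such that
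\[\ell_\la(n)/n\to2+\Delta(\la)\]
almost surely and in mean. For involutions the corresponding problem still leads to determinants, and Baik and E.~Rains \cite{BR} found that the limit law is unaffected until the density on the diagonal reaches a positive critical value. For $\ell_\la(n)$ no determinant is known.

Whether $\Delta(\la)$ vanishes for small $\la$ is the continuum form of the slow bond problem of S.~Janowsky and J.~Lebowitz \cite{JL}. Renormalization arguments \cite{TL,BK,HN}, and series expansions for the lattice form \cite{CLST}, suggested that it does not, and that $\Delta(\la)$ behaves like $e^{-c/\la}$. Positivity was proved by R.~Basu, V.~Sidoravicius and A.~Sly \cite{BSS}. Later S.~Sarkar, Sly and L.~Zhang \cite{SSZ} showed, for the lattice form, that the excess is smaller than every power of $\la$. We know of no earlier bound of the type $\exp(-\la^{-c})$ in either direction.

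We shall prove that for every $\alpha>0$ and all sufficiently small $\la$
\begin{equation}\exp(-\la^{-1-\alpha})\le\Delta(\la)\le\exp(-\la^{-1+\alpha}).\label{main}\end{equation}
The proof also locates the point at which (\ref{bdj}) breaks down when $\la$ depends on $n$. For fixed $\alpha,\beta\in(0,1)$,
\begin{equation}\Pb\Big(\frac{\ell_\la(n)-2n}{n^{1/3}}\le s\Big)\to F(s)\qquad\mbox{if }\la\le(\log n)^{-1-\alpha},\label{stay}\end{equation}
\begin{equation}\Pb\big(\ell_\la(n)-2n\ge n^\beta\big)\to1\qquad\mbox{if }\la\ge(\log n)^{-1+\alpha}.\label{go}\end{equation}
The same holds for the hyperoctahedral group, with its own scale and limit law, when the extra points are also symmetric. These statements follow from Theorems 1 and 2 below. We do not show that $\la\log\Delta(\la)$ converges, and we do not treat the lattice form.

Here is the heuristic reason for the exponent. A longest path of duration $\rho$ fluctuates by $\rho^{1/3}$ in length and wanders a distance $\rho^{2/3}$, so it spends time $\rho^{1/3}$ near a given line. Suppose the line adds $a\rho^{1/3}$ to the length. With probability of order $a$ there is a second route within $a\rho^{1/3}$ of the best, and it will be preferred if it is better placed. Thus doubling $\rho$ should increase $a$ by about $a^2$. Starting from $a=\la$, it takes about $1/\la$ doublings to reach $a=1$.

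In both halves of the proof we average over the position of the line. What remains are questions about near ties in the {\it unperturbed} model, and at any one time these are questions about a random walk. The idea of collecting small gains from near ties on many scales comes from \cite{BSS}. Near maxima of random walks were used for the upper bound in \cite{SSZ}. What is added here is that the gain at one scale is fed into the next, and that both bounds lose only an arbitrarily small power of $\la$ in the term $a^2$.

Sections II--IV concern the unperturbed model. The upper bound is proved in Sec.~V and the lower bound in Secs.~VI and VII.

\sect{2}{II. Paths}

If $(u,v)$ are the coordinates in the square we set $x=(u-v)/2$, $t=(u+v)/2$, and call $t$ time. The Poisson process, extended to the whole plane, is denoted by $\Pi$ and has intensity 2 in these coordinates. A {\it path} on $[s,t]$ is a 1-Lipschitz function $\ga$, identified with its graph. Its weight $\wt(\ga)$ is the number of points of $\Pi$ on it with times in $(s,t]$.

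We write $z\le z'$ if there is a path from $z=(x,t)$ to $z'=(x',t')$. The largest weight of such a path is $L(z,z')=L_1(z,z')$, and the largest number of points covered by two of them is $L_2(z,z')$. Both are superadditive. The {\it deficit} of $\ga$ is $L(z,z')-\wt(\ga)$, and a {\it geodesic} is a path of deficit zero. If a path is cut into pieces, their deficits add up to at most its own. We put $d(z,z')=2\sqrt{(t'-t)^2-(x'-x)^2}$, so that
\begin{equation}\frac{(x'-x)^2}{t'-t}\le2(t'-t)-d(z,z')\le2\,\frac{(x'-x)^2}{t'-t}.\label{par}\end{equation}
The norm in $L^q$ is $\|\cdot\|_q$. Bounds involving $q$ are asserted for every $q\ge1$, with constants depending on $q$.

We take three things from the literature.

(A) $L_1$ and $L_2-L_1$ are the first two rows of a Poissonized Plancherel partition \cite{Gr}. The convergence of moments in \cite{BDJ,BDJ2} gives
\begin{equation}\|L_i-i\,d\|_q\le C(1+d)^{1/3}\qquad(i=1,2).\label{mom}\end{equation}
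After subtracting $d$ and dividing by $(d/2)^{1/3}$, the two rows converge jointly in law, as $d\to\infty$, to the two largest points of the determinantal process with the Airy kernel \cite{BOO,J}.

(B) As $\si\to\infty$,
\[\si^{-1/3}\big[L((x\si^{2/3},s\si),(y\si^{2/3},t\si))-2(t-s)\si\big]\]
converges in law, uniformly on compact subsets of $\{s<t\}$, to the directed landscape $\cL(x,s;y,t)$ \cite{DV}. On such a set $\cL$ is H\"older continuous with any exponents below $1/2$ in space and $1/3$ in time, and the H\"older constant has all moments. Any two points at different times are joined by a geodesic of $\cL$ \cite{DOV}. Almost surely there are no two distinct geodesics of $\cL$ which have the same endpoints and agree near both of them \cite{Bh,D}.

(C) Let $h_0(x)$, $x\in\mathbb R$, be independent of $\Pi$, with $h_0(0)=0$ and with unit steps up and down at the points of two independent Poisson processes of rate one. Take its upper semicontinuous version. Then for every $t>0$ the increments of
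\[h_t(x)=\max_y\,[h_0(y)+L((y,0),(x,t))]\]
have the same law as those of $h_0$ \cite{PS}.

The two-point function of the process in (A) is the Gram determinant of ${\rm Ai}(x+\cdot)$ and ${\rm Ai}(y+\cdot)$ in $L^2(0,\infty)$. So it is at most $C(1+|x|)^2(x-y)^2$ for $|x-y|\le1$. The largest point lies in $[-s^{-1/30},s^{-1/30}]$ except with probability $O(s^3)$. Hence the gap between the two largest points satisfies
\begin{equation}\Pb({\rm gap}\le s)=O(s^{2.9}).\label{gap}\end{equation}

We first make (\ref{mom}) uniform in the endpoints, by a chaining argument of the kind used in \cite{BSS}.

\st{Lemma 1} For $\rho\ge1$ let $Y_\rho(x_0,t_0)$ be the least $Y\ge1$ such that
\[|L_i(z,z')-i\,d(z,z')|\le Y\rho^{1/3}\Big(1+\frac{|x-x_0|+|x'-x_0|}{\rho^{2/3}}\Big)\]
for $i=1,2$ and all $z\le z'$ with times in $[t_0,t_0+\rho]$. Then $\|Y_\rho(x_0,t_0)\|_q\le C$.\medskip

Take $x_0=t_0=0$ and $q\ge72$. By summing over $K=1,2,4,\dots$, it is enough to show that the supremum of $|L_i-id|$ over pairs with $|x|,|x'|\le K\rho^{2/3}$ has norm at most $CK^{1/2}\rho^{1/3}$. Write $\si=t'-t$.

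Pairs with $|x'-x|>\si/2$ or $\si<8^3$ have $\si\le CK\rho^{2/3}$. The rectangle they span in the $(u,v)$-plane lies between two rectangles (the inner one possibly empty) with corners on a grid of mesh $1/K\rho$, and the areas differ by $O(1)$. There are $O((K\rho)^8)$ grid rectangles. By (\ref{mom}) these pairs contribute at most $C(K\rho^{2/3})^{1/3}(K\rho)^{8/q}\le CK^{1/2}\rho^{1/3}$.

For any other pair let $8^{m+1}\le\si<8^{m+2}$, and put $\Lambda_k=4^k\mathbb Z\times8^k\mathbb Z$. For $2\le k\le m$ choose $z_k\in\Lambda_k$ within horizontal distance $4^k$ of the line through $z$ and $z'$, at a time between $8^k$ and $2\cdot8^k$ after $z$. Choose $z_k'$ similarly before $z'$. Then
\[z\le z_2\le\dots\le z_m\le z_m'\le\dots\le z_2'\le z',\]
and all steps have slope at most $3/4$. On a step of duration about $8^k$, $d$ differs by $O(2^k)$ from its linearization in the direction of the line. So superadditivity bounds $(L_i-id)(z,z')$ below by the sum of the values of $L_i-id$ on the steps, less $C2^m$. If instead we choose $z_k$ before $z$ and $z_k'$ after $z'$, it bounds $(L_i-id)(z,z')$ above by the value at $(z_m,z_m')$, less the values on the added steps, plus $C2^m$. In both cases the two steps adjoining $z$ and $z'$ may be dropped, since they have $L_i\ge0$ and $d=O(1)$.

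For each $k$ we have used at most three pairs of points of $\Lambda_k$, of duration $O(8^k)$, out of $O(K^2(\rho/8^k)^4)$ possible ones. So the norm is at most $C\sum_{8^k\le\rho}2^k(K^2(\rho/8^k)^4)^{1/q}\le CK^{1/2}\rho^{1/3}$. This proves the lemma.\medskip

Suppose a path with times in $[t_0,t_0+\rho]$ has endpoints within $B\rho^{2/3}$ of $x_0$ and deficit at most $D\rho^{1/3}$. Cut it at a point whose horizontal distance from the chord is $H\rho^{2/3}$. The second derivative of $2\sqrt{1-v^2}$ is at most $-2$, so the cut lowers $d$ by at least $4H^2\rho^{1/3}$. Lemma 1 gives $4H^2\le D+Y(3+6B+2H)$, and so
\begin{equation}H\le B/100+C(Y+\sqrt D),\qquad Y=Y_\rho(x_0,t_0).\label{trans}\end{equation}

The time intervals $[j\rho,(j+1)\rho]$ are the {\it slabs} of scale $\rho$. For a path $\ga$ crossing the $j$th slab we write
\[k_j=\Big\lfloor\frac{\ga(j\rho)}{\rho^{2/3}}\Big\rfloor,\qquad\xi_j=\frac{|\ga((j+1)\rho)-\ga(j\rho)|}{\rho^{2/3}},\qquad Y_j=Y_\rho(k_j\rho^{2/3},j\rho).\]
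If $\ga$ is a geodesic on this slab, then (\ref{trans}) with $B=\xi_j+1$ gives
\begin{equation}\max\ga-\min\ga\le C(\xi_j+Y_j)\rho^{2/3},\qquad\xi'\le0.9\,\xi_j+CY_j,\label{osc}\end{equation}
where $\xi'$ belongs to either half of the slab, at scale $\rho/2$.

\sect{3}{III. Sums along a path}

We shall have to compare scales whose ratio is exponentially large, so we cannot assume that all slabs are well behaved. The next lemma, which is in the spirit of the lattice animal bounds of \cite{M}, says that a path cannot visit too many exceptional places.

\st{Lemma 2} Let $Z_j(k)\ge0$, for $0\le j<m$ and $k\in\mathbb Z$, be random variables. Suppose that the families $Z_j(\cdot)$ with $j$ in any one residue class mod 7 are independent, and put $\mu_q=\sup\|Z_j(k)\|_q$. There is a random variable $\Xi$ with $\|\Xi\|_q\le C\mu_{4q}$ such that for all integer sequences $(k_j)$
\[\sum_jZ_j(k_j)\le C\mu_4V+\Xi,\qquad V=m+|k_0|+\sum_j|k_j-k_{j-1}|.\]

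We may treat the residue classes separately. Suppose first that the $Z_j(k)$ are indicators of events of probability at most $p$. The number of sets of $s$ pairs $(j,k_j)$ which lie on some sequence with $V\le v$ is at most
\[\binom ms2^s\binom{\lfloor v\rfloor+s}s\le(C_1v/s)^{2s},\]
since there are none unless $s\le m\le v$. Take $v=s/(2C_1p^{1/3})$. The probability that all $s$ events occur for one of these sets is at most $(p^{1/3}/4)^s$. Let $\Xi$ be the largest $s$ for which this happens, or zero. Then $\sum Z_j(k_j)\le2C_1p^{1/3}V+\Xi$ and $\|\Xi\|_q\le Cp^{1/3q}$.

In general we apply this to the events $Z_j(k)>u$, with $p=p(u)$ the supremum of their probabilities, and integrate over $u$. Markov's inequality gives $\int p(u)^{1/3q}\,du\le C\mu_{4q}$, and the lemma follows.

\st{Lemma 3} There is a constant $C_0$ with the following property. Let $\rho,B\ge1$ and $m\ge B^3$. Outside an event of probability $O(m^{-q})$, every path on $[0,m\rho]$ with endpoints in $|x|\le B(m\rho)^{2/3}$ and deficit at most $B(m\rho)^{1/3}$ satisfies $\sum_j(\xi_j+Y_j)\le C_0m$.\medskip

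Bound the weight above slab by slab, and below on the whole interval, using Lemma 1 and (\ref{par}). With $Y=Y_{m\rho}(0,0)$ this gives
\[\sum\xi_j^2\le\sum Y_j(3+\xi_j)+(8B^2+4BY)\,m^{1/3}.\]
So $\sum\xi_j^2\le7\sum Y_j^2+24m$ when $Y\le m^{1/3}$. By Lemma 2, $\sum Y_j^2\le C(m+\sum\xi_j)$ when $\Xi\le m$. Together these give $\sum(\xi_j^2+Y_j^2)\le Cm$, which proves the lemma.\medskip

Now fix $T\ge1$. Among the paths on $[0,T]$ ending at $(b,T)$, let $\pi_b$ be the leftmost one maximizing $h_0(\ga(0))+\wt(\ga)$. It is a geodesic. We write $\pi=\pi_0$. The {\it loss} of a path on $[0,T]$ ending at $(0,T)$ is the amount by which it falls short of this maximum. A {\it random slab} of scale $\rho=2^{-i}T\ge1$ is one of the slabs in $[0,T]$, chosen uniformly and independently of everything else.

\st{Lemma 4} Let $j$ be a random slab and let $k_j,\xi_j,Y_j$ refer to $\pi$. Then $\|\xi_j\|_q\le C$, and $\|Z_j(k_j)\|_q\le C\mu_{4q}$ for every family as in Lemma 2. In particular $\|Y_j\|_q\le C$.\medskip

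Let $q\ge2$ and write $M(\rho)=\|\xi_j\|_q$. Comparison with the geodesic from the origin shows that $u=|\pi(0)|/T^{2/3}$ satisfies
\[u^2\le Y_T(0,0)\,(2+u)+T^{-1/3}h_0(\pi(0)).\]
Since $\sup_xT^{-1/3}h_0(x)/(1+|x|T^{-2/3})$ has bounded moments, $M(T)\le C$. It follows that $EV\le C(1+M(\rho))\,T/\rho$ at scale $\rho$. Lemma 2, applied to the $q$th powers, gives
\[\|Z_j(k_j)\|_q\le C\mu_{4q}(1+M(\rho))^{1/q}.\]
Hence by (\ref{osc}), $M(\rho/2)\le0.9\,M(\rho)+C(1+M(\rho))^{1/q}$. So $M$ is bounded, and both assertions follow.

\sect{4}{IV. Near ties}

For $0\le t\le T$ and $|x|\le T-t$ put
\[X_t(x)=h_t(x)+L((x,t),(0,T)),\qquad\cN_t(\eta)=\{x:X_t(x)\ge\max X_t-\eta\}.\]
The two summands are independent, and the leftmost maximizer of $X_t$ is $\pi(t)$. The set $\cN_t(\eta)$ consists of the positions at time $t$ of the paths with loss at most $\eta$.

\st{Lemma 5} For $\eta\ge1$ the expected Lebesgue measure of $\cN_t(\eta)$ is at most $C\eta^2$, and
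\[\Pb({\rm diam}\,\cN_t(\eta)\ge w)\le C\eta/\sqrt w.\]

Take a largest subset of $\cN_t(\eta)$ whose points are at least $2w$ apart, and let $\nu$ be its size. Consider the intervals $J=[il,(i+1)l]$ with $i\in\mathbb Z$ and $l=w,2w,4w,\dots$. Let $E_J$ be the event that on each of the two closed half-lines adjoining $J$ there is a point, within $4l$ of $J$, at which $X_t$ is within $\eta$ of its maximum over that half-line. Let $E_J'$ be the event that these two maxima differ by at most $\eta$.

Between consecutive points of our subset, at a distance in $[2l,4l)$, there is a $J$ of length $l$ for which $E_J\cap E_J'$ occurs. By (C), the increment of $h_t$ across $J$ is independent of the data which determine $E_J$. Given these data, $E_J'$ confines the increment to an interval of length $2\eta$. Therefore
\[E\nu-1\le\sum_JC\eta\,|J|^{-1/2}\,\Pb(E_J).\]
On $E_J$ some point within $4l$ of $J$ belongs to $\cN_t(\eta)$, wherever the overall maximum may be. So a point of our subset is within $6l$ of $J$. Thus for each $l$ at most $C\nu$ of the $E_J$ occur, and
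\[E\nu-1\le C_2\eta\,w^{-1/2}E\nu.\]
Since $\nu$ is bounded, for $w\ge4C_2^2\eta^2$ we get $E\nu\le2$ and $\Pb(\nu\ge2)\le2C_2\eta/\sqrt w$. The measure of $\cN_t(\eta)$ is at most $4w\nu$, and the lemma follows.\medskip

This deals with competing paths that are far apart. Those that stay close together must meet, because of the repulsion (\ref{gap}). Results of this kind for other models are in \cite{H,BHS}.

\st{Lemma 6} There are constants $\dl_0,\si_0>0$ such that the following holds outside an event of probability $O(B^{-q})$ whenever $B\ge1$, $m=\lceil B^3\rceil$ and $\si=\rho/m\ge\si_0$. Let two paths on $[0,\rho]$ have deficits at most $B\rho^{1/3}$, and let the first have endpoints in $|x|\le B\rho^{2/3}$. If they are within $\dl_0\si^{2/3}$ of each other at the times $0,\si,\dots,m\si$, then they have a point of $\Pi$ in common.\medskip

Let $\dl$ be small. For integers $j,k,l$ with $\dl|k-l|\le20C_0+1$ put
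\[z=(k\dl\si^{2/3},j\si),\qquad z'=(l\dl\si^{2/3},(j+1)\si).\]
Call $(j,k,l)$ {\it open} if the $j$th slab of scale $\si$ is crossed by two paths which have no point of $\Pi$ in common, have deficits at most $\dl^{1/2}\si^{1/3}$, and have endpoints $z_1,z_2$ and $z_1',z_2'$ within $2\dl\si^{2/3}$ of $z$ and $z'$. We claim that this has probability at most $\dl^{5/4}$ if $\dl$ is small and $\si$ is large, depending on $\dl$.

Move $z$ backward and $z'$ forward in time by $\tau=\dl^{3/2}\si$, to points $z_-$ and $z_+$. Write $e=\dl^{0.45}\si^{1/3}$. By Lemma 1 at scale $\tau$, and by (B), we have outside an event of probability $\dl^2$
\[L_2(z_-,z_i),\ L_2(z_i',z_+)\ge4\tau-e,\qquad L(z_i,z_i')\ge L(z_-,z_+)-4\tau-e\]
for all possible endpoints.

Take optimal pairs of paths from $z_-$ to $z_1$ and from $z_-$ to $z_2$. Rearrange the four paths pointwise so that $\ga_1\le\ga_2\le\ga_3\le\ga_4$. A point covered by both of the original pairs lies on two consecutive $\ga_i$, so it is covered by both $\{\ga_1,\ga_3\}$ and $\{\ga_2,\ga_4\}$. Hence one of these two pairs covers at least $4\tau-e$ points, and it leads from $z_-$ to $z_1$ and $z_2$. Doing the same at the other end, we see that openness implies
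\[L_2(z_-,z_+)\ge2L(z_-,z_+)-6e.\]
But $2L-L_2$ is the difference of the first two rows. By (A) and (\ref{gap}) the probability is $O(\dl^{1.3})$ for large $\si$, and the claim follows.

Now suppose two paths violate the lemma, with $\dl_0=\dl$. We may assume that $m$ is large and that the conclusion of Lemma 3 holds for the first path. Round its positions at the times $j\si$ down to multiples of $\dl\si^{2/3}$. This gives one of at most $(C/\dl)^{m+1}$ sequences. At most $m/20$ slabs have $\xi_j>20C_0$. In at most $2Bm^{1/3}\dl^{-1/2}\le m/20$ slabs does either deficit exceed $\dl^{1/2}\si^{1/3}$. So at least $9m/10$ steps are open. Different slabs are independent, so the probability is at most $(C/\dl)^{m+1}2^m\dl^{9m/8}$. This is exponentially small in $m$ once $\dl$ is fixed small enough, and the lemma is proved.\medskip

From now on we fix $\ep\in(0,1/1000]$ and write
\[A=\la^{-\ep}.\]
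Constants may depend on $\ep$ but not on $\la$ or on the scales, and $\la$ is always sufficiently small. A quantity is {\it negligible} if it is $O(\la^q)$ for every $q$, and an event is negligible if its probability is.

\st{Lemma 7} Let $\eta\ge1$. The probability that some path of loss at most $\eta$ avoids $\pi$ throughout the interior of a random slab of scale $\rho$ is at most $A^5\eta\rho^{-1/3}$ plus a negligible quantity.\medskip

We may assume $\rho^{1/3}\ge A^5\eta$. Apply Lemma 6 with $B=A$ in the $j$th slab, centered at $k_j\rho^{2/3}$. Its failure, and the event $\xi_j+1>A$, are negligible by Lemma 4. Otherwise $\cN_t(\eta)$ has diameter at least $\dl_0(\rho/m)^{2/3}$ at one of $m+1$ given times. By Lemma 5 this has probability at most $CA^4\eta\rho^{-1/3}$, as required.\medskip

The last lemma of this section lets us pass from $\pi_b$ to all nearly optimal paths at once.

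\st{Lemma 8} Given $\theta\in(0,1/4]$, $K\ge1$ and $\kappa>0$, there are $\dl,c\in(0,1)$ such that for large $T$ the following holds for all $\Pi$ outside an event of probability $\kappa$. Let $\ga$ be any path on $[-\theta T,(1+\theta)T]$ which stays in $|x|\le KT^{2/3}$ and has deficit at most $\dl T^{1/3}$, and let $|b-\ga(T)|\le\dl T^{2/3}$. Then, with probability at least $c$ over $h_0$, the path $\pi_b$ meets $\ga$ during both $[0,\theta T]$ and $[(1-\theta)T,T]$.\medskip

At a cost $\kappa/4$ we may assume $Y_T(0,0)\le K'$, a constant. At the same cost we may assume that Lemma 6 holds, with a large constant $B$, on both of the stated intervals. It then suffices that $\pi_b$ be within $\dl'T^{2/3}$ of $\ga$ at the times $sT$, for a fixed $\dl'>0$ and a fixed finite set of $s\in[0,1]$.

We claim that, for small $\dl$ and large $T$ and at a further cost $\kappa/4$, this is true of every geodesic on $[0,T]$ whose endpoints are within $\dl T^{2/3}$ of $\ga(0)$ and $\ga(T)$. If not, take sequences $\dl\to0$, $T\to\infty$ along which the claim fails, and a coupling in which the convergence in (B) is almost sure. With positive probability there are infinitely many failures. By (\ref{trans}) the rescaled positions of the two paths are bounded. Passing to the limit, we obtain points $p_{-\theta},p_0,p_s,p_1,p_{1+\theta}$ at the indicated times, with $0<s<1$, such that
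\[\cL(p_{-\theta};p_{1+\theta})=\cL(p_{-\theta};p_0)+\cL(p_0;p_s)+\cL(p_s;p_1)+\cL(p_1;p_{1+\theta}).\]
The same identity holds with $p_s$ replaced by a different point at time $s$. Concatenating geodesics of $\cL$ contradicts the last statement of (B), and the claim is proved.

It remains to make $\pi_b$ start within $\dl T^{2/3}$ of $x_0=\ga(0)$. Put $u=(x-x_0)/T^{2/3}$. Lemma 1 and (\ref{par}) give
\[L((x_0,0),(b,T))-L((x,0),(b,T))\ge(u^2/2-C')\,T^{1/3},\]
where $C'$ depends only on $K$ and $K'$. So it is enough that $h_0(x)-h_0(x_0)$ be less than the right side whenever $|u|\ge\dl$. The probability of this is bounded below, by Donsker's theorem for bounded $u$ and the maximal inequality for large $u$. This completes the proof.

\sect{5}{V. The upper bound}

We now put extra points on the line $x=y$, at the times of an independent Poisson process of rate $\la$. The same times are used for all $y$. A {\it $y$-geodesic} is a path which maximizes, among paths with its endpoints, the number of points of both kinds. Any piece of it is again a $y$-geodesic. Its deficit, which as always refers to $\Pi$ alone, is at most the number of extra points on it.

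For a time interval $I$, let $G^y(I)$ be the largest number of extra points on a $y$-geodesic with times in $I$. This is increasing and subadditive in $I$, and its values on nonoverlapping intervals are independent. We write $G(T)=G^0([0,T])$, so that
\begin{equation}0\le\ell_\la(n)-\ell(n)\le G(n).\label{gain}\end{equation}

\st{Theorem 1} Let $a=A^{11}\la$ and $f(\rho)=a\rho^{1/3}+A\rho^\ep$. For small $\la$,
\[EG(\rho)\le f(\rho)\qquad\mbox{for }1\le\rho\le T_*=\exp(A^{-20}/\la).\]

The inequality is clear for $\rho\le A^4$, since $EG(\rho)\le\la\rho$. We assume it for $\rho\le T$, where $A^4\le T\le T_*$, and shall show that
\begin{equation}EG(T)\le f(T)/2.\label{half}\end{equation}
By subadditivity it then holds for $\rho\le2T$, and the theorem follows by induction.

First we pass to higher moments. Rosenthal's inequality for nonnegative summands gives, for $m\le\rho\le T$,
\[\|G(\rho)\|_q\le C\big(m\,f(\rho/m)+m^{1/q}\|G(\rho/m)\|_q\big).\]
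Also $f(\rho/m)\le m^{-\ep}f(\rho)$. Take $q\ge2/\ep$, and then a constant integer $m$ with $Cm^{1/q-\ep}\le1/2$. Since $G(\rho)$ has bounded moments for $\rho\le m$, we obtain
\begin{equation}\|G(\rho)\|_q\le Cf(\rho)\qquad(1\le\rho\le T).\label{Gq}\end{equation}

\st{Lemma 9} Define $\pi$ on $[0,T']$, where $1\le T'\le T$. Let $S^y$ be the largest number of extra points on a $y$-geodesic with both endpoints on $\pi$. Then
\[\int ES^y\,dy\le CT'a/A.\]

For almost every $y$ no extra point lies on $\pi$. So each extra point of the $y$-geodesic lies on an {\it excursion}, a maximal piece whose interior avoids $\pi$. Substituting an excursion into $\pi$ gives a path whose loss is at most the number of extra points on the excursion. Call the excursion light if this number is at most $2A^5$, and heavy otherwise.

An extra point $(y,t)$ on a light excursion has $y\in\cN_t(2A^5)$. By Lemma 5 these points contribute at most $C\la A^{10}T'=CT'a/A$.

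To a heavy excursion we assign the scale $\rho=2^{-i}T'\ge1$ for which its duration is in $[2\rho,4\rho)$, and a slab $j$ of that scale which it crosses. If it is too short for this, we assign the least scale $\rho\in[1,2)$ and the slab in which it starts. In either case its times lie in the union $I_j$ of the slabs $j-3,\dots,j+3$.

Fix $\rho$ and let $j$ be a random slab. For real $u$ put $y=(k_j+u)\rho^{2/3}$ and $G_u=G^y(I_j)$. Let $E_u$ be the event that some $y$-geodesic has a heavy excursion to which $(\rho,j)$ is assigned. The contribution of this scale is at most
\begin{equation}\frac{T'}{\rho^{1/3}}\int E[G_u;\,E_u]\,du.\label{scale}\end{equation}

By Lemma 4 and (\ref{Gq}), $\|G_u\|_q\le Cf(\rho)\le CA\rho^{1/3}$. On $E_u$ a path of deficit at most $G_u$ goes from $\pi$ to the line and back during $I_j$. So by (\ref{trans}) and (\ref{osc}),
\[|u|\le C\Big(\sum_{|i-j|\le3}(\xi_i+Y_i)+Y_{7\rho}(k_j\rho^{2/3},(j-3)\rho)+(G_u\rho^{-1/3})^{1/2}\Big),\]
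the sum being over slabs in $[0,T']$. By Lemma 4 the right side has norm at most $CA^{1/2}$, so $\Pb(E_u)\le C(A^{1/2}/|u|)^q$. Therefore the parts of (\ref{scale}) with $|u|>A$ or $G_u>Af(\rho)$ are negligible multiples of $T'$.

The remaining part vanishes unless $f(\rho)>2A^4$. In that case $\rho$ is not the least scale, and $f(\rho)\le2a\rho^{1/3}$. Indeed, $A\rho^\ep$ is at most $A^4$ when $\rho\le\la^{-3}$ and at most $A^4\la\rho^{1/3}$ otherwise. Lemma 7, with $\eta=Af(\rho)$, bounds this part by
\[\frac{T'}{\rho^{1/3}}\cdot2A\cdot Af(\rho)\cdot\frac{A^6f(\rho)}{\rho^{1/3}}\le8A^8a^2T',\]
apart from a negligible multiple of $T'$. There are $O(A^{-20}/\la)$ scales, so the total is at most $CT'a/A$. This proves the lemma.\medskip

To prove (\ref{half}), let $\kappa$ be small and let $\theta$ be the reciprocal of a large integer. Let $G^*$ be the largest value of $G^0$ on the $1/\theta$ slabs of scale $\theta T$ in $[0,T]$. By (\ref{Gq}) with $q=2/\ep$,
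\[EG^*\le C\theta^{\ep/2}f(T).\]

Suppose $G(T)>8G^*$, and let $\ga$ be a 0-geodesic with $G(T)$ extra points. By trimming it we may assume that its endpoints are within distance one of the line. Its time interval $[t_1,t_2]$ has length more than $6\theta T$. Choose $s<t$ in $\theta T\mathbb Z$ with $s-t_1$ and $t_2-t$ in $[\theta T,2\theta T)$.

The deficit of $\ga$ is at most $G(T)$. Since $T\ge A^4$, the mean of $G(T)/T^{1/3}$ tends to zero with $\la$, uniformly in $T$. Using (\ref{trans}) we can therefore find $K,\dl,c$, depending only on $\theta$ and $\kappa$, such that outside an event of probability $3\kappa$ Lemma 8 applies to $\ga$ with $[s,t]$ in place of $[0,T]$. Here we have used that lemma for each of the boundedly many possible pairs $s,t$, with an independent initial walk at time $s$.

If the corresponding path $\pi_b$ meets $\ga$ near both ends, then the parts of $\ga$ before the first meeting and after the second are each covered by four slabs. So $G(T)\le8G^*+S_{s,t,b}$, where $S_{s,t,b}$ is defined like $S^0$ with $\pi_b$ in place of $\pi$. This happens with conditional probability at least $c$ for all $b$ in an interval of length $\dl(\theta T)^{2/3}$. By translation invariance Lemma 9 bounds $\int ES_{s,t,b}\,db$. Using (\ref{Gq}) on the exceptional event, we find that
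\[EG(T)\le C\theta^{\ep/2}f(T)+C\kappa^{1/2}f(T)+C(\theta,\kappa)\,aT^{1/3}/A.\]
Choosing $\theta$ and $\kappa$ small, and then $\la$ small, gives (\ref{half}). The theorem is proved.\medskip

By (\ref{gain}) and subadditivity, $\Delta(\la)\le f(T_*)/T_*\le T_*^{-1/2}$. Since $\ep$ is arbitrary, this is the upper bound in (\ref{main}).

For (\ref{stay}) we may assume by monotonicity that $\la=(\log n)^{-1-\alpha}$. If $\ep$ is small then $n\le T_*$, so $EG(n)=o(n^{1/3})$, and (\ref{stay}) follows from (\ref{bdj}). In the hyperoctahedral case each of the halves $t\le n/2$ and $t\ge n/2$ is distributed as before. So the extra points increase the length by at most $2f(n/2)$ in mean, and the limit theorem of \cite{TW2} is likewise unchanged.

\sect{6}{VI. Detours}

For the lower bound we need to know that near ties really occur, at nearly the rate Lemma 5 allows, and between all pairs of endpoints. There are no extra points in this section.

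Let $Q$ be the power of two in $[1/\la,2/\la)$. Let $r\ge Q^6$ be a power of two, and let $\la^{3/2}\le\eta\le1$. All estimates will be uniform in $r$ and $\eta$. We put
\[T=Q^3r,\qquad R=Q^3T,\]
and denote by $r_1$ the power of two in $[A^{30}r,2A^{30}r)$.

A {\it detour} from a geodesic $\ga$ at a time $t\in r\mathbb Z$ is a path $\ga'$ on $[t-2r_1,t+2r_1]$ with these properties: it has its endpoints on $\ga$, it lies weakly on one side of $\ga$, it is a geodesic before $t$ and a geodesic after $t$, its deficit is at most $\eta r^{1/3}$, and
\[|\ga'(t)-\ga(t)|\ge r^{2/3}/2.\]
Detours are called disjoint if their time intervals are.

\st{Lemma 10} With probability tending to one as $\la\to0$, the path $\pi$ has at least $A^{-33}\eta T/r$ disjoint detours within $[T/8,7T/8]$.\medskip

Write $w=r^{2/3}$. We consider the times $t\in r\mathbb Z\cap[T/4,3T/4)$, and call $t$ a {\it tie} if $\cN_t(\eta\sqrt w)$ has diameter at least $w$. Let $m$ be the power of two in $[A^2/\eta,2A^2/\eta)$. Divide the times into $T/2mr$ arithmetic progressions, each with $m$ terms and difference $T/2m$. We shall show that most progressions contain a tie.

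Put $\Lambda=(\log1/\la)^{0.3}$, and call $t$ {\it regular} if the following hold.

(i) $|\pi(t)|\le AT^{2/3}$, and every interval $[lw,(l+1)w]$, $l\in\mathbb Z$, in $|x|\le2AT^{2/3}$ contains at most $w+\Lambda^2\sqrt w$ upward steps of $h_t$.

(ii) $X_t(x)\ge\max X_t-\Lambda\sqrt w$ whenever $|x-\pi(t)|\le3w$.

(iii) Every path of loss at most $2\Lambda\sqrt w$ meets $\pi$ in each of the first two slabs of scale $T/8m$ which begin at or after $t$.

A uniformly chosen $t$ is regular with probability tending to one. For (i) we use Lemma 4, (\ref{osc}) and the Poisson tail bound $e^{-c\Lambda^4}$, the number of intervals being polynomial in $1/\la$. For (ii), leave $\pi$ at time $t-r$, pass through $(x,t)$ and return at time $t+r$. By Lemma 1 the loss is at most $\sqrt w$ times a fixed polynomial in the $\xi_j$ and $Y_j$ of these two slabs, and Lemma 4 applies. For (iii) we use Lemma 7 and $m\le\la^{-2}$.

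Fix a term $t$ of a progression, and let $B_t$ be the event that no later term is a tie. This event, and $X_t$ up to a constant, are determined by the increments of $h_t$ and the points of $\Pi$ after time $t$. Suppose that $t$ is regular, that $t$ is not a tie, and that $B_t$ occurs. Put $l=\lfloor\pi(t)/w\rfloor$. We modify $h_t$ by adding upward steps, one at a time, at independent uniform points of $J=[(l+2)w,(l+3)w]$.

The maximum of $X_t$ over $x\ge(l+2)w$ is initially more than $\eta\sqrt w$ below $X_t(\pi(t))$. Each new step raises it by 0 or 1. By (ii) it reaches $X_t(\pi(t))$ after at most $\Lambda\sqrt w$ steps. So there are at least $\eta\sqrt w$ values of $k\le\Lambda\sqrt w$ such that, after $k$ steps, $t$ is a tie and the leftmost maximizer is still $\pi(t)$.

Moreover $B_t$ still occurs. To see this let $t'$ be a later term, and let $x$ belong to the modified set $\cN_{t'}(\eta\sqrt w)$. A best path through $(x,t')$ for the modified profile, continued optimally back to time zero, had loss at most $2\Lambda\sqrt w$ originally. By (iii) we can reroute it along $\pi$, without lowering its weight, through the point $z$ of $\pi$ at the time separating the two slabs. Its part after $z$ then has deficit at most $\eta\sqrt w$. Following $\pi$ as far as $z$, and then this part, shows that $x$ belongs to the original set $\cN_{t'}(\eta\sqrt w)$.

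For fixed $l$ and $k$, the law of the modified increments has density
\[N(N-1)\cdots(N-k+1)/w^k\]
with respect to the original one, where $N$ is the number of upward steps in $J$. By (i) this is at most $e^{2\Lambda^3}$ on the configurations we have produced. These configurations determine $l$, through the leftmost maximizer. Summing over $l$ and $k$, and using $(\Lambda\sqrt w+1)e^{2\Lambda^3}\le A\sqrt w$, we get
\[\eta\,\Pb(t\mbox{ is regular and not a tie},\ B_t)\le A\,\Pb(t\mbox{ is a tie},\ B_t).\]

The events on the right are disjoint as $t$ runs through a progression. Averaging over $t$, we see that a uniformly chosen progression contains no tie with probability at most $o(1)+A/\eta m=o(1)$. So with probability tending to one there are at least $T/4mr\ge\eta T/8A^2r$ ties.

Discard a time $t$ if some path of loss at most $\eta\sqrt w$ avoids $\pi$ throughout the interior of a slab of scale $r_1$ adjacent to the one containing $t$. By Lemma 7 the expected number discarded is $O(A^{-5}\eta T/r)$. So with probability tending to one at least $\eta T/16A^2r$ ties remain.

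At each of them take a best path through a point of $\cN_t(\eta\sqrt w)$ at distance at least $w/2$ from $\pi(t)$. Replace it by $\pi$ up to its last meeting with $\pi$ before $t$, and from its first meeting after $t$. It is still a best path through that point, and so it gives a detour. Each of these detours overlaps $O(A^{30})$ others, and the lemma follows.

\st{Lemma 11} Outside a negligible event, any two points $(x,0)$ and $(x',R)$ with $|x|,|x'|\le AR^{2/3}$ are joined by a geodesic having at least $A^{-34}\eta R/r$ disjoint detours.\medskip

We use the $m=Q^3$ slabs of scale $T$. By Lemma 3 and (\ref{osc}) there is a constant $K$ such that, outside a negligible event, every geodesic between such points has two properties. First, $V\le Cm$. Second, for at least $3m/4$ values of $j$ with $0<j<m-1$ it stays within $KT^{2/3}$ of $k_jT^{2/3}$ on the slabs $j-1,j,j+1$.

Call $(j,k)$ {\it good} if every geodesic across these three slabs which stays within $KT^{2/3}$ of $kT^{2/3}$ can be altered, inside the $j$th slab, to a geodesic having $A^{-33}\eta T/r$ disjoint detours there. Let $p$ be the probability that $(0,0)$ is not good.

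Apply Lemma 8 with $\theta=1/8$. If $\pi_b$ meets a geodesic in the first and last eighths of the slab, then the part of $\pi_b$ between the meetings can be substituted into it. Hence, if $p'$ is the probability of failure in Lemma 10, integration over $|b|\le(K+1)T^{2/3}$ gives
\[c\,\dl\,(p-\kappa)\le(K+1)\,p'.\]
Since $\kappa$ is arbitrary, $p\to0$ as $\la\to0$.

By Lemma 2 the number of $j$ for which $(j,k_j)$ is not good is at most $Cp^{1/4}m+\Xi$. This is less than $m/4$ outside a negligible event. We can therefore alter the geodesic in $m/2$ different slabs, which proves the lemma.

\sect{7}{VII. The lower bound}

Let $L^y(z,z')$ be the largest number of points of both kinds on a path from $z$ to $z'$ when the extra points are on $x=y$, and put
\[\Gamma^y(z,z')=E[L^y(z,z')\mid\Pi]-L(z,z')\ge0.\]
For a power of two $\rho\ge A^6$, we say that $\cP(\rho,a)$ holds if, with probability at least $1-\la^{50}$,
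\begin{equation}\int_{|y|\le3A\rho^{2/3}}\Gamma^y((x,0),(x',\rho))\,dy\ge a\rho\qquad\mbox{for all }|x|,|x'|\le A\rho^{2/3}.\label{P}\end{equation}
In this section $a$ is a variable, the effective strength of the line at scale $\rho$.

\st{Theorem 2} For small $\la$ there are $\rho\le\exp(A^{195}/\la)$ and $|y|\le\rho$ such that $\rho\ge1$ and
\[EL^y((0,0),(0,\rho))\ge2\rho+\rho^{1/3}.\]

We begin by showing that $\cP(\rho,A^{-19}\la)$ holds when $\rho$ is the power of two in $[A^6,2A^6)$. We may assume $Y_\rho(0,0)\le A^{1/2}$. Then every geodesic between the given endpoints has at least $\rho$ points and stays in $|x|\le2A\rho^{2/3}$.

Call a step from one point to the next thin if the rectangle it spans in the $(u,v)$-plane has a side less than $1/8\rho$. Given the first point, a thin step confines the second to a set of area $1/2$ in that plane. So the expected number of chains of $\rho$ points in our region with only thin steps is $O(\rho^22^{-\rho})$, which is negligible.

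Thus some step of the geodesic spans a rectangle of area at least $1/128\rho^2$ in the $(x,t)$-plane. All its points lie on geodesics, so it is contained in $|x|\le2A\rho^{2/3}$. An extra point inside it increases the length. If the line $x=y$ meets it in a segment of length $l$, then $\Gamma^y\ge1-e^{-\la l}\ge\la l/2$. The integral in (\ref{P}) is therefore at least $\la/256\rho^2\ge A^{-19}\la\rho$.

The next lemma is the step from $a$ to $a+a^2$.

\st{Lemma 12} If $a\ge A^{-19}\la$, then $\cP(\rho,a)$ implies $\cP(Q^{12}\rho,a')$, where
\[a'=a\,\big(1+A^{-175}\min(a,1)\big).\]

We use Sec.~VI with $r=Q^6\rho$, so that $R=Q^{12}\rho$, and with $\eta=A^{-82}\min(a,1)$. Call a slab of scale $\rho$ in $[0,R]$ {\it bad} if the translate of (\ref{P}) centered at $k\rho^{2/3}$ fails in it for some integer $k$ with $|k|\le3AQ^8$. The slabs are independent, so the probability that two are bad is at most $(7AQ^{20}\la^{50})^2\le\la^{50}/2$. We assume that at most one is bad.

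Outside a negligible event we may also assume the conclusion of Lemma 11, and that $Y_\si(x_0,t_0)\le A^{1/2}$ for all powers of two $\si\in[\rho,R]$, all $x_0\in\si^{2/3}\mathbb Z$ with $|x_0|\le3AR^{2/3}$, and all $t_0\in\rho\mathbb Z\cap[0,R]$.

Take endpoints $z,z'$ and a geodesic $\ga_0$ as in Lemma 11. By (\ref{trans}) and (\ref{osc}) it stays in $|x|\le2AR^{2/3}$ and has $\xi_j\le CA$ at all these scales. By (\ref{trans}) at scale $4r_1$, each detour lies, together with the part of $\ga_0$ which it replaces, in a vertical strip of width $A^{22}r^{2/3}$.

Let $\ga$ be obtained from $\ga_0$ by taking any set of the detours. It is a geodesic on each slab of scale $r$, with $\xi_j\le A^{22}$. Iterating (\ref{osc}), and using $0.9<2^{-1/7}$, we find that its oscillation on a slab of scale $\si\in[\rho,r]$ is at most
\[C\big(A^{22}(\si/r)^{1/7}+A^{1/2}\big)\,\si^{2/3}.\]
This has two consequences. The oscillation on a slab of scale $\rho$ is at most $(A-1)\rho^{2/3}$. And on a slab of scale about $A^{-34}r$ it is at most $r^{2/3}/8$, so the area between any detour and $\ga_0$ is at least $A^{-35}r^{5/3}$.

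Put $W=A^{23}r^{2/3}$ and
\[\varphi(x)=W^{-2}(W-|x|)_+,\qquad\psi(x)=W^{-2}(W-4A\rho^{2/3}-|x|)_+.\]
Then $\int\varphi=1$ and $\int\psi\ge1-\la^4$. If $z_j$ is the point of $\ga$ at time $j\rho$ and $D(\ga)$ is its deficit, superadditivity gives
\[\Gamma^y(z,z')\ge\sum_j\Gamma^y(z_j,z_{j+1})-D(\ga).\]
Multiply by $\varphi(y-b)$ and integrate over $y$. In a slab which is not bad we use (\ref{P}) centered at $k_j\rho^{2/3}$. The values of $y$ occurring there are within $4A\rho^{2/3}$ of $\ga(t)$ for every $t$ in the slab, so $\varphi(y-b)\ge\psi(\ga(t)-b)$. Allowing for one bad slab, we obtain
\begin{equation}\int\varphi(y-b)\,\Gamma^y(z,z')\,dy\ge a\int_0^R\psi(\ga(t)-b)\,dt-D(\ga)-\frac{a\rho}W.\label{sm}\end{equation}

The left side does not involve $\ga$, so we may choose $\ga$ according to $b$. The detours contribute additively to the right side, and we take exactly those whose contribution is positive. Consider one detour. For $b$ in an interval of length $W/2$, the function $\psi(\cdot-b)$ is linear on its strip and increases, with slope $W^{-2}$, toward the side on which the detour lies. For these $b$ its contribution is at least
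\[aA^{-35}r^{5/3}W^{-2}-\eta r^{1/3}\ge\tfrac12\,aA^{-81}r^{1/3}.\]

Now integrate (\ref{sm}) over $|b|\le\frac52AR^{2/3}$. The path $\ga_0$ gives at least $(1-\la^4)aR$. Each of the $A^{-34}\eta R/r$ detours adds at least $\frac14A^{-58}ar$. The last term costs less than $\la^4aR$. Hence
\[\int_{|y|\le3AR^{2/3}}\Gamma^y(z,z')\,dy\ge aR\,\big(1-2\la^4+\tfrac14A^{-174}\min(a,1)\big)\ge a'R,\]
and the lemma is proved.\medskip

To double $a$ we need at most $\lceil A^{175}/\min(a,1)\rceil$ applications of the lemma. So $O(A^{194}/\la)$ applications take us from $a=A^{-19}\la$ to $a\ge A^2$. Each multiplies the scale by $Q^{12}$. Thus $\cP(\rho,A^2)$ holds for some $\rho\le\exp(A^{195}/\la)$.

Taking expectations in (\ref{P}) with $x=x'=0$, we find a $y$ with $|y|\le3A\rho^{2/3}\le\rho$ and $E\Gamma^y\ge A\rho^{1/3}/12$. By (\ref{mom}), $EL((0,0),(0,\rho))\ge2\rho-C\rho^{1/3}$. Adding these proves Theorem 2.\medskip

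A path from $(0,0)$ to $(0,n)$ can move to $x=-y$ in time $|y|$, return there after every $\rho$ units of time, and move back at the end. So $\ell_\la(n)$ is at least the sum of $\lfloor n/\rho\rfloor-2$ independent variables, each distributed as $L^y((0,0),(0,\rho))$. These have mean at least $2\rho+\rho^{1/3}$ and variance $O(\rho^2)$. It follows that $\Delta(\la)\ge\rho^{-2/3}$. Since $\ep$ is arbitrary, this is the lower bound in (\ref{main}).

For (\ref{go}) we may assume by monotonicity that $\la=(\log n)^{-1+\alpha}$. If $\ep$ is small then $\rho=n^{o(1)}$, and (\ref{go}) follows from Chebyshev's inequality. In the hyperoctahedral case a path through the center of the square shows that the length is at least twice a variable distributed as $\ell_\la(n/2)$, so the same conclusion holds.

\end{document}
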